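\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coroalph}[theoalph]{Corollary}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem*{mainlemm}{Main Lemma}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{exam}[lemm]{Example}

\newcommand{\partn}[1]{{\smallskip \noindent \textbf{#1.}}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\wtf}{\widetilde{f}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Equidistribution of periodic points]{Periodic points are equidistributed in positive characteristic, with explicit exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

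\begin{abstract}
We study the periodic points of a rational map~$f$ of degree $d \ge 2$ over an algebraically closed field of characteristic~$p>0$.
Over an ultrametric field of characteristic zero, Favre and Rivera-Letelier proved that periodic points, counted with multiplicity, are equidistributed.
This is false for~$z+z^p$.
Our main result determines all the maps for which it is false: They are those having an iterate conjugate to a cyclic quotient of~$z+z^q$, with~$q$ a power of~$p$.
The proof rests on an upper bound for the lower ramification numbers of a rational map.
We also show that~$f^n$ has~$d^n+O(d^{3n/4})$ distinct fixed points unless~$f$ preserves a pluri-differential, and at least a constant times~$d^n$ unless~$f$ is dynamically affine.
It follows that a rational map that is not conjugate to an additive polynomial has cycles of every sufficiently large length.
\end{abstract}

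\maketitle

\section{Introduction}
This article concerns the number and the location of the periodic points of a rational map in positive characteristic.
Let~$f$ be a rational map of degree~$d \ge 2$ over an algebraically closed field.
For a fixed point~$x$ of the iterate~$f^n$, denote by~$m_n(x)$ its \emph{multiplicity} as a solution of~$f^n(z)=z$.
These multiplicities add up to~$d^n+1$.
Denote by~$N_n$ the number of distinct fixed points of~$f^n$, and put
$$ \nu_n := \frac{1}{d^n+1} \sum_{f^n(x)=x} m_n(x)\,\delta_x . $$

In characteristic zero there are three basic facts.
First, $N_n=d^n+O(1)$, because there are finitely many parabolic cycles and their multiplicities are bounded.
Second, $f$ has cycles of every sufficiently large length; Baker found the precise exceptions~\cite{Bak64}.
Third, $\nu_n$ converges to the equilibrium measure~$\mu_f$ of~$f$.
This is due to Lyubich in the complex setting~\cite{Lyu83}, and to Favre and Rivera-Letelier in the ultrametric setting, where the measures live on the Berkovich projective line~\cite[Th\'eor\`eme~B]{FavRiv10}.

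In characteristic~$p>0$ the multiplicity of a parabolic point is unbounded, and over~$\Fpbar$ every cycle without a critical point is parabolic.
All three facts fail for~$z+z^p$, whose iterate of order~$n=p^j$ is~$z+z^{p^n}$.
This leaves the problem of deciding for which maps equidistribution holds.
Okuyama gave a potential theoretic characterization~\cite{Oku13} and an arithmetic criterion~\cite{Oku16}.
To apply them one has to control the multiplicities, and to our knowledge the problem has remained open.

Our main result is its solution.
For a power~$q>1$ of~$p$ and a positive divisor~$\ell$ of~$q-1$, put
$$ P_{q,\ell}(z) := z \left( 1+z^{\frac{q-1}{\ell}} \right)^{\ell},
\quad \text{so that} \quad
P_{q,\ell}(z^\ell)=(z+z^q)^\ell . $$

\begin{maintheo}
Let~$K$ be an algebraically closed field of characteristic~$p>0$ that is complete for a nontrivial ultrametric norm, and let~$f$ in~$K(z)$ be of degree at least~$2$.
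Then~$\nu_n$ converges weakly to~$\mu_f$ if and only if no iterate of~$f$ is conjugate to one of the polynomials~$P_{q,\ell}$.
\end{maintheo}

The starting point is an idea of Lindahl and Rivera-Letelier~\cite{LinRiv16a,LinRiv16b}: The location of the periodic points in a disk is governed, through Weierstrass factorization, by the order of contact of the iterates with the identity.
If~$x$ is a fixed point of~$f^s$ of multiplier~$1$, these orders of contact are recorded by the \emph{lower ramification numbers}~$m_{sp^j}(x)-1$, $j \ge 0$, studied by Sen~\cite{Sen69}.
In~\cite{LinRiv16b} the idea is applied to germs for which these numbers are as small as possible, by computing the first Taylor coefficients of the iterates; see~\cite{KalKir21,NorRiv20} for extensions.
We use it at the other extreme.
A failure of equidistribution forces the lower ramification numbers of the reduction of~$f$ to be as large as the degree allows, up to a constant.
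We show that the Taylor coefficients of high iterates are then tied by algebraic relations, and that these relations produce an algebraic group.

The statements about multiplicities do not involve a norm, and we describe them next.
In the rest of the introduction~$k$ is an algebraically closed field of characteristic~$p>0$, and~$f$ is in~$k(z)$ and of degree~$d\ge2$.

\subsection{Most periodic points are simple}
A \emph{pluri-differential} is an expression $\omega=A(z)\,dz^e$, with~$e\ge1$ and~$A$ a nonzero rational function.
It is \emph{invariant} if $f^*\omega=\omega$.
For example, $dz$ is invariant by every map of the form~$z+h(z^p)$.
See~\cite{Bui05} for a study of these forms.

\begin{theoalph}
\label{t:count}
If~$f$ has no invariant pluri-differential, then
$$ N_n=d^n+O\left(d^{3n/4}\right). $$
If it has one, then there are~$c>0$ and an integer~$r\ge1$ such that $N_n\le(1-c)d^n$ for every sufficiently large multiple~$n$ of~$r$.
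\end{theoalph}

In the first case the number of cycles of length~$n$ is thus asymptotic to~$d^n/n$.
This applies to~$z^2+1$ over~$\Fpbar$ for every~$p\ge5$ (Example~\ref{e:quadratic}).
As far as we know, for separable maps over~$\Fpbar$ the asymptotic behavior of~$N_n$ had only been determined for the maps in the next definition, see~\cite{Bri12,Bri16,ByCoHo20}.

\subsection{Periodic points of large multiplicity}

\begin{defi}
\label{d:affine}
The map~$f$ is \emph{dynamically affine} if, after a conjugation, there are a Galois covering of smooth projective curves $\pi\colon C\to\PP$ and a morphism $F\colon C\to C$ with $\pi\circ F=f\circ\pi$, of one of the following types.
\begin{itemize}
\item \emph{Additive}: $C=\PP$, $\pi(z)=z^\ell$ with~$p\nmid\ell$, and~$F$ is an additive polynomial commuting with multiplication by the $\ell$-th roots of unity.
\item \emph{Multiplicative}: $C=\PP$ and~$F(z)=z^{\pm d}$.
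\item \emph{Elliptic}: $C$ has genus~$1$.
\end{itemize}
\end{defi}

\begin{theoalph}
\label{t:bounded}
If~$f$ is not dynamically affine, then for every~$\varepsilon>0$ there is an integer~$J$ such that for every~$n\ge1$
$$ \sum_{f^n(x)=x} \max\{m_n(x)-J,0\}\le\varepsilon d^n . $$
In particular, there is~$c>0$ such that~$N_n\ge cd^n$ for every~$n$.
\end{theoalph}

By analogy with the terminology of~\cite{LinRiv16b}, call~$f$ \emph{maximally ramified} if $d^{-n}\max_x m_n(x)$ does not tend to~$0$.

\begin{theoalph}
\label{t:maximal}
The map~$f$ is maximally ramified if and only if one of its iterates is conjugate to one of the polynomials~$P_{q,\ell}$.
\end{theoalph}

Pezda extended Baker's theorem to polynomials in positive characteristic~\cite{Pez94,Pez96}, and to certain classes of rational maps~\cite{Pez98}.
We obtain its qualitative form for all rational maps.

\begin{coroalph}
\label{c:periods}
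If~$f$ is not conjugate to an additive polynomial, then it has a cycle of length~$n$ for every sufficiently large~$n$.
\end{coroalph}

Bridy conjectured that the zeta function $\zeta_f(t):=\exp\left(\sum_{n \ge 1} N_nt^n/n\right)$ of a separable map over~$\Fpbar$ is transcendental, and proved it for dynamically affine maps~\cite{Bri16}.
We do not settle this conjecture, but we obtain some information outside the dynamically affine case.

\begin{coroalph}
\label{c:zeta}
If~$f$ has no invariant pluri-differential, then $(1-dt)\zeta_f(t)$ extends to a holomorphic function without zeros on~$|t|<d^{-3/4}$.
If~$f$ has one and is not dynamically affine, then~$\zeta_f$ is not rational.
\end{coroalph}

\subsection{Strategy and organization}
At a multiple fixed point of~$f^n$, the rational function~$f^{n-a}$ approximates a branch of the algebraic function~$f^{-a}$.
Pulling back by an iterate to strengthen an approximation is a device of Silverman~\cite{Sil93}.
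Roth's theorem fails in positive characteristic, so we use instead the method of Kolchin and Osgood~\cite{Kol59,Osg75}: A very good rational approximation to an algebraic function satisfies the same differential equations of small weight.
Equations of order~$1$ suffice for Theorem~\ref{t:count}, which is proved in~\S\ref{s:multiple}.

The other results need equations of all orders.
Our main technical result, stated as the Main Lemma in~\S\ref{s:reduction}, is that a map whose iterates satisfy them is dynamically affine.
It is in the spirit of Casale's theorem on the Galois envelope of a complex rational map~\cite{Cas06}.
In~\S\ref{ss:algebraic} we deduce from it Theorems~\ref{t:bounded} and~\ref{t:maximal} and the corollaries, and in~\S\ref{ss:equidistribution} the Main Theorem.
The Main Lemma is proved in~\S\ref{s:main lemma}.

\section{Multiple periodic points of rational maps}
\label{s:multiple}
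In~\S\ref{ss:bound} we bound multiplicities by means of differential equations, and in~\S\ref{ss:count} we prove Theorem~\ref{t:count}.
Dynamically affine maps are treated in~\S\ref{ss:affine}.

In this section~$k$ is algebraically closed of characteristic~$p$, and~$f$ in~$k(z)$ is separable and of degree~$d\ge2$.
Nothing is lost by this: If~$f$ is inseparable, then all multiplicities are~$1$ and there is no invariant pluri-differential, so Theorems~\ref{t:count}, \ref{t:bounded}, \ref{t:maximal} and their corollaries are immediate.

\subsection{Preliminaries}
\label{ss:preliminaries}
The \emph{Hasse derivatives} of~$\varphi$ in~$k(z)$ are defined by
$\varphi(z+t)=\sum_{j\ge0}\varphi^{[j]}(z)t^j$.
By Hensel's lemma they extend uniquely to every separable algebraic extension of~$k(z)$.

A \emph{differential polynomial} is an element~$Q$ of~$k[X,Y_0,Y_1,\ldots]$, and we put
$$ Q[\varphi]:=Q\left(z,\varphi,\varphi^{[1]},\varphi^{[2]},\ldots\right). $$
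It has \emph{order} at most~$J$ if it does not involve~$Y_j$ for~$j>J$.
Give~$X$ weight~$0$ and~$Y_j$ weight~$j+1$.
The \emph{weight} of~$Q$ is the largest weight of its monomials.

For an integer~$a\ge1$, let~$\alpha$ be a root of~$f^a(\alpha)=z$.
The field~$k(\alpha)$ is separable of degree~$d^a$ over~$k(z)$, and contains all the~$\alpha^{[j]}$.
We say~$Q$ \emph{annihilates~$f^{-a}$} if~$Q[\alpha]=0$.
Since the roots are conjugate over~$k(z)$, the same equation then holds for every power series solution of~$f^a(\alpha)=z$.

\begin{lemm}
\label{l:degrees}
Let~$w$ in~$k(z)$ be of degree~$D\ge1$.
\begin{enumerate}
\item[1.] If~$Q$ has weight at most~$B$ and~$Q[w]\ne0$, then~$Q[w]$ has at most $BD+\deg_XQ$ zeros in~$k$, counted with multiplicity.
\item[2.] If~$R$ in~$k[X,Y_0]$ is nonzero and~$R(z,w)=0$, then~$\deg_XR\ge D$.
\end{enumerate}
\end{lemm}
\begin{proof}
Write~$w=A/E$ with~$A$ and~$E$ coprime polynomials.
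Applying the Leibniz rule to~$Ew=A$, we find by induction that~$E^{j+1}w^{[j]}$ is a polynomial of degree at most~$(j+1)D$.
So, if~$b$ is the weight of~$Q$, then~$E^bQ[w]$ is a polynomial of degree at most~$bD+\deg_XQ$.
This proves part~$1$.
In part~$2$, Gauss' lemma shows that~$E(X)Y_0-A(X)$ divides~$R$.
\end{proof}

\subsection{An upper bound for multiplicities}
\label{ss:bound}
The map~$f$ is injective on its periodic points but not on~$\PP(k)$.
So we can always choose a coordinate in which~$\infty$ is not periodic.

\begin{lemm}
\label{l:bound}
Suppose~$\infty$ is not periodic.
Let~$n>a\ge1$ and~$J\ge1$, and let~$Q$ annihilate~$f^{-a}$ and have order at most~$J$ and weight at most~$B$.
If~$Q[f^{n-a}]\ne0$, then
$$ \sum_{f^n(x)=x}\max\{m_n(x)-J,0\}\le Bd^{n-a}+\deg_XQ . $$
\end{lemm}
\begin{proof}
Put~$w:=f^{n-a}$ and let~$x$ be such that~$m:=m_n(x)>J$.
Then~$x$ and~$w(x)$ are finite and~$(f^n)'(x)=1$, so~$f^a$ is unramified at~$w(x)$.
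Let~$\alpha$ in~$k[[z-x]]$ be the local inverse of~$f^a$ with~$\alpha(x)=w(x)$.
We have
$$ w=\alpha\circ f^n\equiv\alpha \mod (z-x)^m . $$
Hence~$w^{[j]}\equiv\alpha^{[j]}$ modulo~$(z-x)^{m-J}$ for~$j\le J$.
Since~$Q[\alpha]=0$, the function~$Q[w]$ vanishes at~$x$ to order at least~$m-J$.
Now apply part~$1$ of Lemma~\ref{l:degrees}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:count}}
\label{ss:count}
Assume~$\infty$ is not periodic, and put
$$ E_n:=d^n+1-N_n=\sum_{f^n(x)=x}(m_n(x)-1). $$
In parts~$1$ and~$2$ we suppose~$f$ has no invariant pluri-differential, and in part~$3$ that it has one.

\partn{1}
We can assume~$E_s\neq0$ for some~$s$.
Then there is no pluri-differential~$\omega$ and constant~$\kappa$ with~$f^*\omega=\kappa\omega$.
Indeed, comparing leading coefficients at a fixed point of~$f^s$ of multiplier~$1$ would give~$\kappa^s=1$, so~$\omega^s$ would be invariant.

Given~$n\ge9$, put
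$$ a:=\left\lfloor\frac{n-7}{2}\right\rfloor, \quad D:=d^a, \quad B:=\left\lceil\sqrt{3D}\right\rceil, \quad w:=f^{n-a}, $$
and note that~$B^2\le6D$.
Let~$Q$ in~$k[X,Y_0,Y_1]$ have degree at most~$B$ in each variable.
It annihilates~$f^{-a}$ if and only if
$$ Q\left(f^a(\alpha),\alpha,1/(f^a)'(\alpha)\right)=0 . $$
After clearing denominators, the left side is a polynomial in~$\alpha$ of degree at most~$3BD+B$.
Since~$(B+1)^3>3BD+B+1$, there is a nonzero solution~$Q$.
Its weight is at most~$3B$.
We prove in part~$2$ that~$Q[w]\ne0$.
Lemma~\ref{l:bound} with~$J=1$ then gives the desired estimate
$$ E_n\le3Bd^{n-a}+B=O\left(d^{n-a/2}\right)=O\left(d^{3n/4}\right). $$

\partn{2}
Suppose~$Q[w]=0$, and let~$P$ be an irreducible factor of~$Q$ with~$P[w]=0$.
Write $P=\sum_{i=0}^eP_i(X,Y_0)Y_1^i$ with~$P_e\ne0$.
Note that
\begin{equation}
\label{e:room}
4dB^2\le24d^{a+1}<d^{a+7}\le\deg w .
\end{equation}
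So~$e\ge1$ by part~$2$ of Lemma~\ref{l:degrees}.
Since~$P$ is irreducible and~$w'\ne0$, we also have~$P_0\ne0$.
Let~$P^*$ be the polynomial obtained by clearing denominators in
$$ P\left(f(X),f(Y_0),Y_1\frac{f'(Y_0)}{f'(X)}\right). $$
It has degree~$e$ in~$Y_1$ and degree at most~$3dB$ in~$X$.
Composing~$P[w]=0$ with~$f$ and using~$w\circ f=f\circ w$, we get~$P^*[w]=0$.
The resultant of~$P$ and~$P^*$ with respect to~$Y_1$ thus vanishes at~$(z,w)$, and its degree in~$X$ is at most~$4dB^2$.
By~\eqref{e:room} and Lemma~\ref{l:degrees} it is zero.
Therefore~$P$ and~$P^*$ are proportional over~$k(X,Y_0)$, and~$R:=P_0/P_e$ satisfies
\begin{equation}
\label{e:web}
R(f(X),f(Y_0))\,f'(X)^e=R(X,Y_0)\,f'(Y_0)^e .
\end{equation}

Let~$Z$ be the divisor of zeros, or of poles, of~$R$ on~$\PP\times\PP$, with its vertical and horizontal components removed.
By~\eqref{e:web} we have~$(f\times f)^*Z=Z$.
Pulling back multiplies the bidegree by~$d$, so~$Z=0$.
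Hence~$R=A(X)/A_1(Y_0)$ for rational functions~$A$ and~$A_1$.
Separating variables in~\eqref{e:web}, we find that~$(A\circ f)(f')^e/A$ is constant.
This contradicts the first paragraph of part~$1$.

\partn{3}
Among the pluri-differentials~$\omega=A\,dz^e$ with~$f^*\omega=\kappa\omega$ for a root of unity~$\kappa$, choose one with~$e$ minimal.
Then~$A$ is not an $l$-th power for any prime~$l$ dividing~$e$.
Moreover~$p\nmid e$, since otherwise~$dA/A$ would be a nonzero invariant differential; compare~\cite[Lemma~$2.4$]{Bui05}.
So~$u^e=A(z)$ defines a cyclic covering $\pi\colon C\to\PP$ of degree~$e$.
Choose~$\kappa_1$ with~$\kappa_1^e=\kappa$, and let~$r$ be its order.
The map $F(z,u):=(f(z),\kappa_1u/f'(z))$ lifts~$f$, and multiplies~$\theta:=u\,dz$ by~$\kappa_1$.
It is separable of degree~$d$, so~$C$ has genus at most~$1$ by the Riemann--Hurwitz formula.
In either genus~$F^n$ has at least~$(d^{n/2}-1)^2$ fixed points, counted with multiplicity.

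Let~$S$ be the finite set of zeros and poles of~$\theta$ and of ramification points of~$\pi$.
Let~$n$ be a multiple of~$r$, and~$c$ a fixed point of~$F^n$ of multiplicity~$m$.
We always have~$m_n(\pi(c))\ge m/e$.
If~$c$ is not in~$S$, then $m_n(\pi(c))=m$, and~$m\ge2$ because~$F^n$ preserves~$\theta$.
Summing over~$c$, we obtain
$$ eE_n\ge\frac{(d^{n/2}-1)^2}{2e}-\#S . $$
This proves the second assertion of the theorem.
\qed

\begin{exam}
\label{e:quadratic}
Let~$p$ be odd and~$f(z)=z^2+b$ with~$b\ne0$.
Suppose $\omega=A\,dz^e$ is invariant, and put~$s(x):=e+\ord_x\omega$.
Then $s(x)=\deg_x(f)\,s(f(x))$.
So~$s(\infty)=0$, and the orders of~$\omega$ at the finite points add up to~$-e$.
Every finite point has an iterated preimage at which~$s=e$, so~$s>0$ on~$k$.
It follows that~$0$ is not periodic, that~$s$ only takes the values~$e$ and~$e/2$ on~$k$, and that~$s=e/2$ on the forward orbit of~$b$.
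This orbit thus has at most two points, which forces~$b=-2$.
\end{exam}

\subsection{Dynamically affine maps}
\label{ss:affine}
The following estimates are of the kind used in~\cite{Bri16}.
We include a proof, since we also need to control a norm.

\begin{lemm}
\label{l:affine}
Let~$f$ be dynamically affine, with the notation of Definition~\ref{d:affine}.
\begin{enumerate}
\item[1.] In the multiplicative type~$p\nmid d$, and in the elliptic type the multiplier of every cycle of~$f$ is a root of unity.
In both types $\max_xm_n(x)=O(n^2)$.
\item[2.] In the additive type, suppose no iterate of~$f$ is conjugate to one of the polynomials in the Main Theorem.
Then~$\max_xm_n(x)=o(d^n)$.
Moreover, let~$\zeta^\ell=1$ and let~$b_nz^{D_n}$ be the term of lowest degree of~$F^n(z)-\zeta z$.
Then~$D_n=o(d^n)$, and~$\log|b_n|\ge-o(d^n)$ for every ultrametric norm on~$k$.
\end{enumerate}
\end{lemm}
\begin{proof}
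The map~$F$ is separable of degree~$d$.
Let~$\Gamma$ be the Galois group of~$\pi$.
The pull-back of the diagonal by~$\pi\times\pi$ is the sum of the graphs of the elements of~$\Gamma$.
So, denoting by~$I_c$ the order of contact at a point~$c$ of~$C$, whenever~$f^n$ fixes~$\pi(c)$ we have
\begin{equation}
\label{e:contact}
m_n(\pi(c))\le\sum_{\gamma\in\Gamma}I_c(F^n,\gamma).
\end{equation}
At a critical point of~$F$ each term is at most~$1$.

\partn{1}
The first assertion follows from the separability of~$F$.
In the elliptic type, if~$f^n$ fixes~$\pi(c)$, then some~$\gamma^{-1}\circ F^n$ fixes~$c$.
This is a separable endomorphism of the elliptic curve~$(C,c)$, and it is integral over~$\mathbb{Z}$.
So its multiplier is a nonzero element of~$\Fpbar$.
The multiplier of~$f^n$ at~$\pi(c)$ is a power of it.

In the multiplicative type, each~$\gamma$ in~$\Gamma$ satisfies $F\circ\gamma=\gamma'\circ F$ for some~$\gamma'$ in~$\Gamma$, so it preserves~$\{0,\infty\}$.
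Thus in both types~$F$ and~$\gamma$ are translates of endomorphisms~$F_0$ and~$\gamma_0$ of a group~$G$, which is~$\mathbb{G}_m$ or an elliptic curve.
For~$c$ in~$G$, the number~$I_c(F^n,\gamma)$ is at most the inseparable degree~$\deg_i(F_0^n-\gamma_0)$.
The function~$\deg_i$ is multiplicative, each condition~$\deg_i\ge D$ defines a two-sided ideal of~$\operatorname{End}(G)$, and~$\deg_i(p)\le p^2$.
Since~$\gamma_0^{\#\Gamma}=1$, we have
$$ \deg_i(F_0^n-\gamma_0)\le\deg_i\left(F_0^{n\#\Gamma}-1\right). $$
The integers~$s\ge1$ with~$\deg_i(F_0^s-1)>p^2$, if any, are the multiples of some~$r$.
The binomial formula gives
$$ \deg_i(F_0^{rj}-1)=\deg_i(j)\deg_i(F_0^r-1)\le j^2\deg_i(F_0^r-1). $$
Together with~\eqref{e:contact}, this proves part~$1$.

\partn{2}
At a finite point~$c$ we have~$I_c(F^n,\zeta z)\le D_n$, so by~\eqref{e:contact} it is enough to estimate~$D_n$ and~$b_n$.
Put~$\lambda:=F'(0)$.

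Suppose~$\lambda^n\ne\zeta$, so that~$D_n=1$ and~$b_n=\lambda^n-\zeta$.
If~$|b_n|<1$, then~$\lambda$ has norm~$1$ and is not a root of unity, while its reduction has some finite order~$r$.
In that case
$$ |b_n|\ge|\lambda^{n\ell}-1|\ge|\lambda^r-1|^{n\ell}. $$

Suppose~$\lambda^n=\zeta$.
Let~$r\ge1$ be minimal with~$\lambda^{r\ell}=1$, and write~$n=rp^jn'$ with~$p\nmid n'$.
Consider the additive polynomial
$$ \Delta(z):=\lambda^{-r}F^r(z)-z=bz^q+\text{terms of higher degree}, $$
where~$b\ne0$ and~$q>1$ is a power of~$p$.
In the ring of additive polynomials under composition, $\lambda^r$ commutes with~$F$, so
$$ F^n-\zeta=\zeta\left(\left(1+\Delta^{p^j}\right)^{n'}-1\right). $$
Hence~$D_n=q^{p^j}\le q^{n/r}$ and $|b_n|=|b|^{(D_n-1)/(q-1)}$.
This gives the desired estimates if~$q<d^r$.
If~$q=d^r$, then $\lambda^{-r}F^r(z)=z+bz^q$.
This polynomial commutes with the $\ell$-th roots of unity, so~$\ell$ divides~$q-1$.
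After a change of scale we have~$b=1$ and~$f^r=P_{q,\ell}$, which is excluded.
\end{proof}

\section{A reduction}
\label{s:reduction}
We now deduce the remaining results from the following lemma, whose proof occupies~\S\ref{s:main lemma}.

Let~$K$ be an algebraically closed field of characteristic~$p$ with an ultrametric norm, possibly trivial, and denote by~$\|\cdot\|$ the Gauss norm on~$K(z)$.
A rational map~$f$ has \emph{good reduction} if its reduction~$\wtf$ has the same degree as~$f$.
When the norm is trivial, so is~$\|\cdot\|$, and~$\wtf=f$.

\begin{mainlemm}
Let~$f$ in~$K(z)$ be of degree~$d\ge2$, with good and separable reduction.
Suppose there are~$c>0$ and integers~$n_i\to+\infty$ with the following property: For every~$a\ge1$ and every differential polynomial~$Q$ of weight at most~$cd^a$ that annihilates~$f^{-a}$, we have
$$ \lim_{i\to+\infty}\left\|Q[f^{n_i-a}]\right\|=0 . $$
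Then~$f$ is dynamically affine.
\end{mainlemm}

\subsection{Proof of Theorems~\ref{t:bounded} and~\ref{t:maximal} and of the corollaries, assuming the Main Lemma}
\label{ss:algebraic}
As explained in~\S\ref{s:multiple}, we can assume that~$f$ is separable and that~$\infty$ is not periodic.

\begin{proof}[Proof of Theorem~\ref{t:bounded}]
Suppose the inequality fails for some~$\varepsilon>0$ and every~$J$.
Then for each~$i$ there is~$n_i$ with
$$ \sum_x\max\{m_{n_i}(x)-i,0\}>\varepsilon d^{n_i}, $$
and necessarily~$n_i\to+\infty$.
Let~$Q$ annihilate~$f^{-a}$ and have weight at most~$\varepsilon d^a/2$.
By Lemma~\ref{l:bound} we have~$Q[f^{n_i-a}]=0$ for every large~$i$.
The Main Lemma, with the trivial norm, shows that~$f$ is dynamically affine.

For the last assertion, take~$\varepsilon=1/2$ and note that $d^n+1\le JN_n+d^n/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:maximal}]
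The direct implication follows from Theorem~\ref{t:bounded} and Lemma~\ref{l:affine}.
Conversely, if~$s$ is a power of~$p$, then the $s$-th iterate of~$z+z^q$ is~$z+z^{q^s}$.
So
\begin{equation}
\label{e:model}
P_{q,\ell}^s(z)-z=P_{q^s,\ell}(z)-z=\ell z^{1+\frac{q^s-1}{\ell}}+\text{terms of higher degree},
\end{equation}
while~$P_{q,\ell}^s$ has degree~$q^s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:periods}]
Only~$O(d^{n/2})$ fixed points of~$f^n$ have minimal period less than~$n$.
So it is enough to find~$c>0$ with~$N_n\ge cd^n/n^2$.
This is given by Theorem~\ref{t:bounded} or by part~$1$ of Lemma~\ref{l:affine}, unless~$f$ is of additive type.
In that case~$\ell>1$ by hypothesis, so there is an $\ell$-th root of unity~$\zeta\ne F'(0)^n$.
The polynomial~$F^n(z)-\zeta z$ has~$d^n$ distinct roots, and their $\ell$-th powers are fixed by~$f^n$.
Thus~$N_n\ge d^n/\ell$.
\end{proof}

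\begin{proof}[Proof of Corollary~\ref{c:zeta}]
The first assertion is immediate from Theorem~\ref{t:count}.
If~$\zeta_f$ is rational, then~$N_n=\sum_\beta c_\beta\beta^n$ for finitely many distinct complex numbers~$\beta$ and nonzero integers~$c_\beta$, and~$N_n\le d^n+1$ forces~$|\beta|\le d$.
For each~$r$, the Ces\`aro limit of~$N_n/d^n$ along the multiples of~$r$ is then the integer~$\sum_{\beta^r=d^r}c_\beta$.
Under the hypotheses of the second assertion, Theorems~\ref{t:count} and~\ref{t:bounded} give an~$r$ for which this limit lies strictly between~$0$ and~$1$.
\end{proof}

\subsection{Proof of the Main Theorem assuming the Main Lemma}
\label{ss:equidistribution}
Let~$K$ and~$f$ be as in the Main Theorem, and put~$d:=\deg f$.
We refer to~\cite{BakRum10} for the Berkovich line and its Laplacian~$\Delta$.
Write~$|\cdot|_\xi$ for the seminorm defined by a point~$\xi$, and~$\xi_G$ for the Gauss point.
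Write~$\|\cdot\|_\rho$ for the supremum norm on~$\{|z|\le\rho\}$.
We use the following known results.
\begin{enumerate}
\item[I.] For every point~$\xi$ of type~II, the measures~$d^{-n}(f^n)^*\delta_\xi$ converge to~$\mu_f$.
The measure~$\mu_f$ does not charge points of~$\PP(K)$, and its support is the Julia set~\cite[Th\'eor\`eme~A]{FavRiv10}.
\item[II.] Let~$U$ be a periodic component of the Fatou set that is not contained in the basin of an attracting cycle.
Then~$\partial U$ is a nonempty finite set of periodic points of type~II, at each of which the first return map has local degree at least~$2$.
This is due to Rivera-Letelier; see~\cite[Proposition~$2.16$]{FavRiv10} and~\cite[Chapter~$9$]{Ben19}.
\end{enumerate}

Part~$1$ of the next proof is the standard potential theoretic reduction, as in~\cite{FavRiv10,Oku13}.

\begin{lemm}
\label{l:disk}
Suppose~$\nu_n$ does not converge to~$\mu_f$.
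Then, after a conjugation, $f$ has good reduction and there are~$c_0>0$, $\rho$ in~$(0,1)$, and infinitely many~$n$ such that~$f^n$ maps the open unit disk to itself and
\begin{equation}
\label{e:close}
\|f^n-z\|_\rho\le\exp(-c_0d^n).
\end{equation}
\end{lemm}
\begin{proof}
\partn{1}
Consider the function
$$ u_n(\xi):=\log|f^n-z|_\xi-\log^+|f^n|_\xi-\log^+|z|_\xi . $$
It extends the logarithm of the chordal distance from~$f^n(z)$ to~$z$.
So it is nonpositive, and a change of coordinate alters it by an amount bounded independently of~$n$.
Up to the sign convention,
$$ \Delta u_n=(d^n+1)\nu_n-(f^n)^*\delta_{\xi_G}-\delta_{\xi_G}. $$
The continuous functions~$\chi$ that are piecewise affine on a finite tree with vertices of type~II, and locally constant off it, are dense among all continuous functions.
For such a function~$\int\chi\,\Delta u_n=\int u_n\,\Delta\chi$ is a fixed linear combination of values of~$u_n$ at points of type~II.
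By Fact~I, there are therefore~$c>0$ and a point~$\xi$ of type~II such that~$u_n(\xi)\le-cd^n$ for all~$n$ in an infinite set~$\mathcal{N}$.

Take a coordinate in which~$\xi=\xi_G$.
Decreasing~$c$ and discarding finitely many~$n$, we have~$\|f^n-z\|\le\exp(-cd^n)$ for~$n$ in~$\mathcal{N}$.
In particular the reduction of~$f^n$ is the identity.
The integers with this last property are the multiples of some~$r$.
Let~$D$ be a residue disk in~$\{|z|\le1\}$ containing no pole of~$f^r$.
Then~$f^r$ is an isometric bijection of~$D$, and
\begin{equation}
\label{e:close on D}
\sup_D|f^n-z|\le\exp(-cd^n) \quad \text{for~$n$ in~$\mathcal{N}$.}
\end{equation}
The Fatou component~$U$ containing~$D$ is thus fixed by~$f^r$ and is not contained in an attracting basin, so Fact~II applies to it.

\partn{2}
Change coordinate so that~$\infty$ is not in the closure of~$U$.
Let~$n$ in~$\mathcal{N}$ be large, and put~$\psi:=\log|f^n-z|$.
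For~$\eta$ in~$\partial U$, let~$d_\eta\ge2$ be the local degree of~$f^n$ at~$\eta$.
Write~$z=a+a'Z$ and~$f^n=b+b'R$, where~$a,a',b,b'$ are in~$K$, and~$Z$ and~$R$ have norm~$1$ at~$\eta$ and reductions of degrees~$1$ and~$d_\eta$.
The reductions of~$1$, $Z$, and~$R$ are linearly independent.
So~$\psi(\eta)\ge\log|a'|$, a bound independent of~$n$.
Moreover, the normalized reduction of~$f^n-z$ at~$\eta$ has degree at most~$d_\eta+1$, so this number bounds the absolute values of the slopes of~$\psi$ at~$\eta$.

Fix a point~$\xi_0$ of type~II in~$D$, and let~$T$ be the finite tree spanned by~$\xi_0$ and~$\partial U$, oriented away from~$\xi_0$.
Since~$f^n-z$ has no pole in~$U$, the slope of~$\psi$ is nonpositive in every direction leaving~$T$ at a point of~$U$.
So at each point of~$T\cap U$ other than~$\xi_0$, the incoming slope is at most the sum of the outgoing slopes along~$T$.
Hence every slope along~$T$ is at most~$\sum_\eta(d_\eta+1)$.
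On the other hand, \eqref{e:close on D} gives~$\psi(\xi_0)\le-cd^n+O(1)$.
We conclude that there are~$c'>0$ and~$\eta$ in~$\partial U$ such that the local degree of~$f^n$ at~$\eta$ is at least~$c'd^n$ for infinitely many~$n$.

As~$\eta$ is periodic, $f$ must have local degree~$d$ at each point of its cycle.
The measures~$d^{-n}(f^n)^*\delta_\eta$ then run through the Dirac masses of this cycle.
By Fact~I, the point~$\eta$ is fixed and~$\mu_f=\delta_\eta$.
So~$f$ has good reduction in a coordinate in which~$\eta=\xi_G$, and~$U$ is a residue disk.
Choose this coordinate so that~$0$ is in~$D$.
Then~\eqref{e:close} follows from~\eqref{e:close on D}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
If an iterate of~$f$ is conjugate to~$P_{q,\ell}$, then by~\eqref{e:model} some limit of the~$\nu_n$ has mass at least~$1/\ell$ at a point of~$\PP(K)$.
By Fact~I this limit is not~$\mu_f$.

Conversely, suppose~$\nu_n$ does not converge to~$\mu_f$.
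Apply Lemma~\ref{l:disk}, and let~$n$ range over the integers it provides.

\partn{1}
On the open unit disk~$f^n-z$ is a power series with integral coefficients.
Its Weierstrass degree~$\widetilde{m}_n$ is the multiplicity of~$0$ as a fixed point of~$\wtf^n$, and $\|f^n-z\|_\rho\ge\rho^{\widetilde{m}_n}$.
So~\eqref{e:close} implies that~$\wtf$ is maximally ramified, and in particular separable.
By Theorem~\ref{t:maximal}, the degree~$d$ is a power of~$p$ and~$\wtf$ has a cycle of multiplier~$0$.
By Hensel's lemma~$f$ has an attracting cycle.

\partn{2}
We verify the hypothesis of the Main Lemma with~$c:=c_0/(2|\log\rho|)$.
Conjugating by a M\"obius map with good reduction that fixes~$0$, assume~$\infty$ is not periodic for~$\wtf$.
Let~$Q$ annihilate~$f^{-a}$, and have weight at most~$cd^a$ and order at most~$J$.
We can assume its coefficients are integral.

Let~$n$ be large and put~$w:=f^{n-a}$.
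The reduction of~$w(0)$ is periodic, hence finite, so on the open unit disk~$w$ is a power series with integral coefficients.
Since~$(\wtf^n)'(0)=1$, the map~$f^a$ sends the residue disk of~$w(0)$ bijectively onto the open unit disk, and its inverse~$\alpha$ is a power series with integral coefficients.
From~$w=\alpha\circ f^n$ and~\eqref{e:close} we get
$$ \left\|w^{[j]}-\alpha^{[j]}\right\|_\rho\le\rho^{-j}\|w-\alpha\|_\rho\le\rho^{-j}\exp(-c_0d^n). $$
As~$Q[\alpha]=0$, it follows that~$\|Q[w]\|_\rho\le\rho^{-J}\exp(-c_0d^n)$.
On the other hand, $Q[w]$ has no pole in the open unit disk, so Weierstrass factorization and Lemma~\ref{l:degrees} give
$$ \|Q[w]\|_\rho\ge\|Q[w]\|\cdot\rho^{cd^n+\deg_XQ}. $$
Thus~$\|Q[w]\|=O(\exp(-c_0d^n/2))$, as required.

\partn{3}
By the Main Lemma~$f$ is dynamically affine.
By part~$1$ above and part~$1$ of Lemma~\ref{l:affine}, it is of additive type.
In the coordinate of Definition~\ref{d:affine} we have
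$$ f^n(z^\ell)-z^\ell=\prod_{\zeta^\ell=1}\left(F^n(z)-\zeta z\right). $$
By~\eqref{e:close}, the left side is~$O(\exp(-c_0d^n))$ on a fixed closed disk, of radius~$\rho'$ say.
The supremum norm on this disk is multiplicative.
An additive polynomial has the same nonconstant Taylor coefficients at every point, so in the notation of Lemma~\ref{l:affine} each factor on the right has norm at least~$|b_n|(\rho')^{D_n}$.
If no iterate of~$f$ were conjugate to one of the polynomials in the statement, this would be at least~$\exp(-o(d^n))$, a contradiction.
\end{proof}

\section{Differential equations satisfied by the iterates}
\label{s:main lemma}
This section is devoted to the Main Lemma, whose hypotheses are assumed throughout.
We first show that in the limit all the Taylor coefficients of~$f^{n_i}$ lie in a single finite extension of~$K(z,f^{n_i})$ (Lemma~\ref{l:finite}).
This extension yields a covering of~$\PP$ to which~$f$ lifts (Lemma~\ref{l:curve}).
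When the covering has genus~$0$, the Taylor expansion is a nontrivial symmetry of the lift (Lemma~\ref{l:symmetry}).
The proof is completed at the end of the section.

Fix a non-principal ultrafilter on the set of indices~$i$.
Let~$L$ be the ring of bounded sequences in~$(K(z),\|\cdot\|)$, modulo those whose norm tends to~$0$ along the ultrafilter.
Since~$\|\cdot\|$ is multiplicative, $L$ is a field.
It contains~$K(z)$ as the constant sequences, and we write~$x$ for the class of~$z$.
We have~$\|\varphi^{[j]}\|\le\|\varphi\|$, and good reduction gives~$\|\varphi\circ f\|=\|\varphi\|$.
So the Taylor expansion and the map~$\varphi\mapsto\varphi\circ f$ induce homomorphisms of $K$-algebras
$$ \Phi\colon L\to L[[t]], \quad \Phi(v)=\sum_{j\ge0}v^{[j]}t^j,
\quad\text{and}\quad \sigma\colon L\to L . $$
Putting~$\delta(t):=f(x+t)-f(x)=f'(x)t+\cdots$, the chain rule reads
\begin{equation}
\label{e:chain}
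\Phi(\sigma(v))=\sum_{j\ge0}\sigma\left(v^{[j]}\right)\delta(t)^j .
\end{equation}

For each integer~$a$, let~$y_a$ be the class of the sequence~$(f^{n_i-a})_i$, which is defined for large~$i$, and put~$y:=y_0$.
Then
\begin{equation}
\label{e:shift}
y_{a-1}=f(y_a)=\sigma(y_a).
\end{equation}
Part~$2$ of Lemma~\ref{l:degrees}, applied to the iterates of~$\wtf$, shows that~$x$ and~$y_a$ are algebraically independent over~$K$.
Since~$\wtf$ is separable, $\|(f^{n_i})'\|=1$, so~$\Phi(y)\ne y$.
Finally, put
$$ M:=K\left(x,y,y^{[1]},y^{[2]},\ldots\right). $$
The identity~$(y^{[j]})^{[l]}=\binom{j+l}{j}y^{[j+l]}$ shows that~$\Phi(M)\subset M[[t]]$.

\begin{lemm}
\label{l:finite}
The field~$M$ is finite and separable over~$K(x,y)$, and
\begin{equation}
\label{e:cartesian}
M=\sigma(M)(x,y).
\end{equation}
\end{lemm}\begin{proof}
\partn{1}
For~$J\ge1$ put
$$ M_a^J:=K\left(x,y_a,y_a^{[1]},\ldots,y_a^{[J]}\right)
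\quad\text{and}\quad
e_a^J:=\left[M_a^J:K(x,y_a)\right]\le+\infty . $$
Apply~$\Phi$ to~\eqref{e:shift} and use~\eqref{e:chain}.
For~$j\ge1$ this expresses~$y_{a-1}^{[j]}$ as~$f'(y_a)y_a^{[j]}$, and also as~$f'(x)^j\sigma(y_a^{[j]})$, in each case up to terms involving derivatives of lower order.
Since~$f'\ne0$, we obtain
\begin{equation}
\label{e:two shifts}
M_a^J=M_{a-1}^J(y_a)
\quad\text{and}\quad
M_{a-1}^J=\sigma\left(M_a^J\right)(x).
\end{equation}
The first equality gives~$e_a^J\le e_{a-1}^J$, and the second~$e_{a-1}^J\le e_a^J$.
So~$e^J:=e_a^J$ is independent of~$a$.
Taking~$a=0$ in~\eqref{e:two shifts} and letting~$J$ vary, we also get~\eqref{e:cartesian}.

\partn{2}
We prove~$e^J\le1/c$ for every~$J$, which shows that~$M$ is finite over~$K(x,y)$.
Suppose there is an integer~$e$ with~$1/c<e\le e^J$.
The span over~$K(x,y_a)$ of the monomials of degree at most~$s$ in~$y_a^{[1]},\ldots,y_a^{[J]}$ increases strictly with~$s$ until it is a ring, and then it is the field~$M_a^J$.
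So there are~$e$ such monomials, of degree less than~$e$, that are linearly independent over~$K(x,y_a)$.
Multiply each of them by~$y_a^s$, for~$0\le s\le d^a/e$.
We obtain more than~$d^a$ monomials in~$Y_0,\ldots,Y_J$ whose values at~$y_a$ are linearly independent over~$K(x)$.
Their weights are at most
$$ d^a/e+e(J+1), $$
which is less than~$cd^a$ if~$a$ is large.

Since~$f^{-a}$ generates an extension of degree~$d^a$ of~$K(z)$, some nontrivial linear combination~$Q$ of these monomials, with coefficients in~$K[X]$, annihilates~$f^{-a}$.
The hypothesis of the Main Lemma says that $Q(x,y_a,y_a^{[1]},\ldots)=0$ in~$L$.
This contradicts the linear independence.

\partn{3}
We have~$[M:M^p]=p^2$, and~$x$ is not in~$M^p$ because~$x^{[1]}=1$.
The field~$M^p(x)$ is stable by Hasse derivatives and is different from~$M$, so it does not contain~$y$.
Therefore~$M=M^p(x,y)$, which means that~$M$ is separable over~$K(x,y)$.
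\end{proof}

Fix a separable closure of~$M$ and extend~$\sigma$ to it.
The map~$\Phi$ extends uniquely to a homomorphism~$N\to N[[t]]$ congruent to the identity, for every separable algebraic extension~$N$ of~$M$.
By this uniqueness~\eqref{e:chain} remains valid.
If~$M'$ is the Galois closure of~$M$ over~$K(x,y)$, then~$\sigma(M')(x,y)$ is Galois over~$K(x,y)$, contains~$M$, and has degree at most that of~$M'$.
So it is equal to~$M'$.
From now on we replace~$M$ by~$M'$, so that~$M$ is Galois over~$K(x,y)$ and still satisfies~\eqref{e:cartesian}.

Let~$\Omega$ be the separable closure of~$K(x)$.
Since~$f$ is separable, $\sigma$ restricts to an automorphism of~$\Omega$.
The compositum~$N:=\Omega M$ is finite and Galois over~$\Omega(y)$, and it is stable by~$\sigma$ and by Hasse derivatives.

\begin{lemm}
\label{l:curve}
There is a Galois covering $\pi\colon C\to\PP$ defined over~$K$ such that~$N=\Omega(C)$, with~$y$ corresponding to~$\pi$.
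The map~$\sigma$ preserves~$K(C)$, and defines a morphism $F\colon C\to C$ with $\pi\circ F=f\circ\pi$.
\end{lemm}
\begin{proof}
For all but finitely many~$b$ in~$K$, the minimal polynomial of a primitive element of~$N$ over~$\Omega(y)$ specializes at~$y=b$ to a separable polynomial.
Fix such a~$b$ and put~$s:=y-b$.
By Hensel's lemma we can regard~$N$ as a subfield of~$\Omega((s))$.
Denote by~$\mathfrak{P}$ the corresponding place of~$N$ over~$\Omega$.

Let~$r\ge1$.
The field~$M_r:=\sigma^r(M)(y)$ is Galois over~$K(f^r(x),y)$, and iterating~\eqref{e:cartesian} gives~$N=\Omega M_r$.
Let~$\tau$ in~$\Gal(\Omega/K(f^r(x)))$ act on~$\Omega((s))$ through the coefficients.
It fixes~$K(f^r(x),y)$ pointwise, so it preserves~$M_r$, and therefore~$N$ and~$\mathfrak{P}$.
Hence it preserves the space~$V_j$ of elements of~$N$ having a pole of order at most~$j$ at~$\mathfrak{P}$ and no other pole.

The space~$V_j$ has finite dimension over~$\Omega$, so it has a unique basis in reduced echelon form with respect to the powers of~$s$.
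This basis is fixed by every~$\tau$ as above.
Its coefficients are thus in
$$ \bigcap_{r\ge1}K(f^r(x))=K . $$
By the Riemann--Roch theorem the spaces~$V_j$ generate the field~$N$.
So~$N=\Omega N_0$, where~$N_0:=N\cap K((s))$.

Since~$\Omega$ and~$K((s))$ are linearly disjoint over~$K$, we have $[N_0:K(y)]=[N:\Omega(y)]$.
Thus~$N_0$ is the function field of a smooth projective curve~$C$ over~$K$, and~$N=\Omega(C)$.
As~$K$ is algebraically closed, $N_0$ is the algebraic closure of~$K(y)$ in~$N$.
It is therefore preserved by~$\Gal(N/\Omega(y))$, so it is Galois over~$K(y)$.
It is also preserved by~$\sigma$, because~$\sigma(y)=f(y)$.
\end{proof}

Suppose now that~$C$ has genus~$0$, and write~$K(C)=K(u)$, so that $\sigma(u)=F(u)$.
The series~$g:=\Phi(u)$ is in~$\Omega(u)[[t]]$ and is congruent to~$u$ modulo~$t$.
It is different from~$u$, because~$\Phi(y)\ne y$.
For a series~$h$ in~$\Omega(u)[[t]]$, denote by~$h^*$ the series obtained by applying~$\sigma$ to the constants in~$\Omega$ and replacing~$t$ by~$\delta(t)$, leaving~$u$ unchanged.
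Then~\eqref{e:chain} with~$v=u$ becomes
\begin{equation}
\label{e:symmetry}
F\circ g=g^*\circ F .
\end{equation}

\begin{lemm}
\label{l:symmetry}
As a function of~$u$, the series~$g$ is a M\"obius map in~$\PGL_2(\Omega[[t]])$.
Moreover, in a suitable coordinate over~$K$, either~$F(u)=u^{\pm d}$ or~$F-F(0)$ is an additive polynomial.
\end{lemm}
\begin{proof}
\partn{1}
Suppose that for some~$j\ge1$ we have~$g\equiv h$ modulo~$t^j$, with~$h$ in~$\PGL_2(\Omega[[t]])$; this holds for~$j=1$.
Write
$$ g\equiv h+t^j\xi(u) \quad\text{and}\quad g^*\equiv h^*+t^j\xi_1(u) \mod t^{j+1}. $$
The function~$\xi_1$ is obtained from~$\xi$ by applying~$\sigma$ to its coefficients and multiplying by~$f'(x)^j$.
So the polar divisors~$Z$ and~$Z_1$ of the vector fields~$\xi\partial_u$ and~$\xi_1\partial_u$ on~$\PP$ have the same degree.
By~\eqref{e:symmetry},
$$ F\circ h-h^*\circ F\equiv t^j\left(\xi_1\circ F-F'\xi\right) \mod t^{j+1}. $$
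Write~$F=A/E$ in lowest terms.
Both~$F\circ h$ and~$h^*\circ F$ are quotients of polynomials of degree at most~$d$ over~$\Omega[[t]]$ that reduce to~$A$ and~$E$.
So $\xi_1\circ F-F'\xi=H/E^2$ for a polynomial~$H$ of degree at most~$2d$.
In other words, this difference is a regular section of the pull-back by~$F$ of the tangent bundle of~$\PP$.
As sections of this bundle, $\xi_1\circ F$ has polar divisor~$F^*Z_1$, and~$F'\xi$ has polar divisor at most~$Z$.
Thus~$d\deg Z_1\le\deg Z$, and~$Z=0$.

So~$\xi$ is a polynomial of degree at most~$2$.
We can then compose~$h$ with a M\"obius map congruent to the identity modulo~$t^j$, so as to have~$g\equiv h$ modulo~$t^{j+1}$.
The first assertion follows by induction.

\partn{2}
Since~$g$ is the identity modulo~$t$, if it maps a point of~$\PP(K)$ into~$\PP(K)$, then it fixes this point.
By~\eqref{e:symmetry} it permutes the critical points of~$F$, so it fixes each of them.
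Put one of them at~$\infty$.
Then~$g(u)=\lambda u+\beta$ with~$\lambda$ and~$\beta$ in~$\Omega[[t]]$, and
\begin{equation}
\label{e:affine symmetry}
F(\lambda u+\beta)=\lambda^*F(u)+\beta^* .
\end{equation}

Suppose~$g$ fixes a point of~$K$, and put this point at~$0$.
Then~$\beta=0$ and~$\lambda\ne1$.
By~\eqref{e:affine symmetry}, $g$ permutes the zeros and the poles of~$F$, so they lie in~$\{0,\infty\}$.
After a change of scale~$F(u)=u^{\pm d}$.

Suppose~$g$ fixes no point of~$K$.
It permutes the poles of~$F$, so~$F$ is a polynomial.
For~$j\ge1$, differentiating~\eqref{e:affine symmetry} gives
$$ \lambda^jF^{[j]}(\lambda u+\beta)=\lambda^*F^{[j]}(u). $$
So~$F^{[j]}$ is constant, since otherwise~$g$ would fix its zeros.
Hence~$F(u+v)-F(u)$ does not depend on~$u$, and~$F-F(0)$ is additive.
\end{proof}

\begin{proof}[Proof of the Main Lemma]
Let~$C$, $\pi$, and~$F$ be given by Lemma~\ref{l:curve}, and let~$\Gamma$ be the Galois group of~$\pi$.
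Since~$F$ is separable of degree~$d\ge2$, the genus of~$C$ is at most~$1$.
If it is~$1$, then~$f$ is of elliptic type.
If it is~$0$, then by Lemma~\ref{l:symmetry} either~$f$ is of multiplicative type or~$F-F(0)$ is additive.

It remains to put this last case in the form of Definition~\ref{d:affine}.
For each~$\gamma$ in~$\Gamma$ there is~$\gamma'$ in~$\Gamma$ with
\begin{equation}
\label{e:deck}
F\circ\gamma=\gamma'\circ F .
\end{equation}
So~$\Gamma$ fixes~$\infty$, the only critical point of~$F$.
If~$\gamma$ is a translation, then so is~$\gamma'$.
The quotient of~$C$ by the translations in~$\Gamma$ is given by an additive polynomial, and~$F$ descends to a map of this quotient that is again additive up to a constant.
We can thus assume~$\Gamma$ contains no nontrivial translation.
It is then cyclic of some order~$\ell$ prime to~$p$.

If~$\ell=1$, put the origin at a finite fixed point of~$F$.
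If~$\ell>1$, put it at the finite fixed point of~$\Gamma$.
Comparing derivatives in~\eqref{e:deck} then gives~$\gamma'=\gamma$, and hence~$F(0)=0$.
In both cases~$F$ is additive and commutes with the $\ell$-th roots of unity, and~$\pi(u)=u^\ell$ up to a M\"obius map.
So~$f$ is of additive type, and the Main Lemma is proved.
\end{proof}

\end{document}
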